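\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Pc}{\Pi_{\mathrm c}}\newcommand{\Ps}{\Pi_{\mathrm s}}
\newcommand{\up}{u_{\mathrm p}}

\title[Long-range scattering for subcubic gKdV]{Large-data long-range scattering for the defocusing generalized Korteweg--de Vries equation with subcubic nonlinearity}
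\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the final state problem for $u_t+u_{xxx}=(|u|^{p-1}u)_x$ in the whole range $1<p<3$. For each scattering datum in a dense class of smooth functions, of any size, we construct a global $H^1$ solution that behaves like the corresponding Airy wave with a phase correction of order $t^{(3-p)/2}$. For $2<p<3$ the solution is determined by its asymptotic expansion, and this defines a modified wave operator. The main step is a polynomial bound for the linearized flow. It comes from a nonlocal modified energy, which couples points up to half a wavelength apart and is adjusted to vanish on the translation mode.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the large-time behavior of real-valued solutions to the defocusing generalized Korteweg--de Vries equation
\begin{equation}\label{gKdV}
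\p_tu+\p_x^3u=\p_xf(u),\qquad f(u)=|u|^{p-1}u,\qquad t,x\in\R,
\end{equation}
where $1<p<3$. We write $\sigma=(p-1)/2\in(0,1)$. Our aim is to solve the final state problem, that is, to find a global solution that approaches a given profile $\up(t)$ as $t\to\infty$.

We first describe the profile. Let $u_+$ be real-valued, with unitary Fourier transform $\widehat{u_+}=Ae^{i\eta}$ on $(0,\infty)$, where $A\ge0$. For $y<0$ put
\[
k_0=\sqrt{-y/3},\qquad \Theta_0=-2k_0^3,\qquad a=\sqrt{2/(3k_0)}\,A(k_0),\qquad \vartheta=\eta(k_0)+3\pi/4,
\]
and let $a=0$ for $y\ge0$. By stationary phase, the free wave $e^{-t\p_x^3}u_+$ behaves like $t^{-1/2}a\sin(t\Theta_0+\vartheta)$ at $y=x/t$. A periodic wave of \eqref{gKdV} with small amplitude $\alpha$ and wave number $k$ has frequency close to $k^3+c_pk\alpha^{2\sigma}$, where
\[
c_p=\frac2\pi\int_0^\pi\sin^{p+1}s\,ds.
\]
For $\alpha\sim t^{-1/2}$ this frequency shift is not integrable in time. We therefore take
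\begin{equation}\label{profile}
\up(t,x)=t^{-1/2}a(y)\sin\Big(t\Theta_0(y)+\vartheta(y)+\sum_{1\le i\le1/\sigma}\gamma_i(t)\Phi_i(y)\Big),\qquad y=\frac xt,
\end{equation}
with $\gamma_i=t^{1-i\sigma}/(1-i\sigma)$ if $i\sigma<1$ and $\gamma_i=\log t$ if $i\sigma=1$. Here $\Phi_1=c_pk_0a^{p-1}$, and this is the only correction when $p>2$. The other $\Phi_i$ depend only on $p$ and $a$; they are given by the recursion in Appendix \ref{app1}.

Let us recall what is known. Small-data scattering was proved for successively smaller powers by Strauss \cite{St}, Ponce--Vega \cite{PV} and Christ--Weinstein \cite{CW}, and for all $p>3$ by Hayashi--Naumkin \cite{HN1}; see also Segata \cite{Se}. C\^ote \cite{Co} constructed large-data wave operators for $p>3$. For $p\le3$, scattering to free waves fails; see Rammaha \cite{Ra}. The case $p=3$ is integrable, and its asymptotics involve a logarithmic phase correction (Deift--Zhou \cite{DZ}). Small-data proofs that do not use integrability are in \cite{HN2,GPR,HG}, and the final state problem is treated in \cite{HN3,HG}. For $p<3$ there are local existence results for special data and numerical studies \cite{LMP,FR}. As far as we know, no solution of \eqref{gKdV} with prescribed dispersive asymptotics has been constructed for any $1<p<3$, even with small data.

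More is known for the nonlinear Schr\"odinger equation below its long-range threshold. Shen--Wu \cite{SW} constructed modified wave operators for all such powers, with small, nonvanishing, analytic data. Kawamoto--Mizutani \cite{KM1,KM2} treated large data for the one-dimensional defocusing equation with nonlinearity $|u|^{2\sigma}u$, $2/\sqrt7<\sigma\le1$. Miyazaki \cite{Mi} studied the Cauchy problem. These arguments use gauge invariance, which \eqref{gKdV} lacks. In addition, the nonlinearity in \eqref{gKdV} contains a derivative, generates all odd harmonics, and fails to be smooth at each of the roughly $t$ zeros of the wave.

\subsection{Main result}
Let $\mathscr X$ be the set of real-valued $u_+$ for which $\eta\in C^\infty((0,\infty))$, $A\in C_c^\infty((0,\infty))$ and
\begin{equation}\label{tame}
|A^{(j)}|\le C_{j,\ep}A^{1-\ep}\qquad\text{for all }j\ge1,\ 0<\ep<1.
\end{equation}

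\begin{theorem}\label{thm1}
Let $1<p<3$, $u_+\in\mathscr X$, and $\beta=\sigma(\lfloor1/\sigma\rfloor+1)-1>0$. Then \eqref{gKdV} has a distributional solution $u\in L^\infty(\R,H^1)\cap C(\R,L^2)$ such that, for every $\ep>0$,
\begin{equation}\label{main}
\|u(t)-\up(t)\|_{H^1}+t^{1/2}\|u(t)-\up(t)\|_{L^\infty}\lesssim t^{-\beta+\ep},\qquad t\ge1.
\end{equation}
If $2<p<3$, then $\beta=p-2$, and there is exactly one such solution in the class of Theorem \ref{thm2} (2). It defines the modified wave operator $W_+:\mathscr X\ni u_+\mapsto u(0)\in H^1$.
\end{theorem}

\begin{remark}
There is no size restriction on $u_+$. Condition \eqref{tame} holds if $A$ vanishes like $e^{-1/|\xi-\xi_0|}$ at the boundary of its support. The set $\mathscr X$ is dense in every real Sobolev space. Indeed, a function in $C_c^\infty((0,\infty))$ has no zeros after adding a suitable arbitrarily small complex constant, and it can then be multiplied by such a cutoff. By \eqref{main}, the solutions decay at the linear rate: $t^{1/2}\|u(t)\|_{L^\infty}\to\max a$. Negative times follow from the symmetry $u(t,x)\mapsto u(-t,-x)$.
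\end{remark}

\begin{remark}
We do not claim uniqueness for $p\le2$, where $f\notin C^2$. For $p>2$, uniqueness holds among solutions that follow the asymptotic expansion to high order. We do not treat asymptotic completeness or the focusing sign; the defocusing sign is used in Lemma \ref{lemY} (1).
\end{remark}

\subsection{Approximate solutions and the phase variable}
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and inner product of real $L^2$, and $\ep>0$ for an arbitrarily small number. Fix an interval $I=[y_-,y_+]\subset(-\infty,0)$ whose interior contains $\operatorname{supp}a$. Cut off $\vartheta$ outside $\operatorname{supp}a$ so that it is supported in this interior.

We extend the free phase as follows. Take $y_2<y_-<y_+<y_1<0$ and a smooth, positive, nonincreasing function $K$ on $\R$ such that
\begin{itemize}
\item $K=k_0$ on $I$, and $K=k_0\mp e^{-1/|y-y_\pm|}$ outside $I$ near $y_\pm$;
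\item $K>k_0$ on $[y_2,y_-)$ and $K<k_0$ on $(y_+,y_1]$;
\item $K$ is constant on $(-\infty,y_2]$ and on $[y_1,\infty)$.
\end{itemize}
Let $\Theta_y=K$, with $\Theta=\Theta_0$ on $I$, and let $h=K^3-\Theta+yK$. Since $h_y=(3K^2+y)K_y$, the function $h$ vanishes on $I$, is positive elsewhere, is constant near $\pm\infty$, and satisfies
\begin{equation}\label{h}
|\p_y^jh|\lesssim h^{1-\ep},\qquad |(3K^2+y)h_y|\lesssim h.
\end{equation}
We use the weights
\[
\alpha=t^{-1/2}a,\qquad g=\alpha^{2\sigma},\qquad \varrho=g+t^{-1},\qquad m=t^{\sigma-2}.
\]
For $F(t,y,s)$ that is $2\pi$-periodic in $s$, we write $F=O^+(\mathrm w)$ in $C^r$ if
\[
\|(t\p_t)^i\p_y^jF\|_{C^r_s}\le C_{i,j,\ep}\,t^\ep\,\mathrm w(t,y)\qquad\text{for all }i,j,\ep.
\]
The default is $r=0$. By \eqref{tame}, $g=O^+(g+t^{-2})$ everywhere, and $\alpha=O^+(\alpha)$ on any set $\{a\ge t^{-M}\}$. We fix $\chi\in C^\infty(\R,[0,1])$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

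\begin{proposition}\label{propapp}
For each large integer $N$ and for large $t$, there are functions $\phi(t,y)$, supported in $I$, and $U(t,y,s)$, with $U|_{s=0}=0$ and $U(t,y,s+\pi)=-U(t,y,s)$, that have the following properties. Put
\[
\theta=t(\Theta+\phi),\quad k=\theta_x,\quad \omega=\theta_t,\quad u_N=\alpha U(t,y,\theta),\quad V=f'(u_N),
\]
and $e=\p_tu_N+\p_x^3u_N-\p_xf(u_N)$.
\begin{enumerate}
\item $U=\sin s+O^+(\varrho)$ in $C^3$, $\phi=O^+(\varrho)$, and $k^3-\omega=h-c_pKg+O^+(\varrho^2)$.
\item $\|e\|+\|\dot e\|\lesssim t^{-N}$, where the dot is $\p_t$ at fixed $\theta$. On $\{a\ge2t^{-2N}\}$ we have $e=O^+(\alpha t^{-N-1})$ and
\begin{equation}\label{frozen}
(kV+k^3-\omega)U_s=k^3(U_s+U_{sss})+O^+(\varrho/t).
\end{equation}
\item \eqref{main} holds for large $t$ with $u_N$ in place of $u$. Moreover, $\|u_{N'}-u_N\|_{H^2}\lesssim t^{1-N}$ for $N'\ge N$.
\end{enumerate}
\end{proposition}

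Theorem \ref{thm1} follows from part (3) and the next result.

\begin{theorem}\label{thm2}
Let $1<p<3$ and $u_+\in\mathscr X$, and let $N$ be sufficiently large.
\begin{enumerate}
\item Equation \eqref{gKdV} has a solution $u\in L^\infty(\R,H^1)\cap C(\R,L^2)$ with $\|u(t)-u_N(t)\|_{H^1}=O(t^{-N/2})$.
\item If $p>2$, there is exactly one solution $u\in L^\infty(\R,H^1)\cap C(\R,L^2)$ with $u_x\in L^1_{\rm loc}(\R,L^\infty)$ and
\begin{equation}\label{class}
\|u(t)-u_N(t)\|_{H^1}+\|\p_x(u-u_N)\|_{L^1((t,t+1),L^\infty)}=O(t^{-N/10}).
\end{equation}
It satisfies the estimate in (1) and does not depend on $N$.
\end{enumerate}
\end{theorem}

We outline the proof. The linearized equation is $w_t+w_{xxx}=(Vw)_x$ with $V\sim t^{-\sigma}$. A direct Gronwall argument can lose a factor $\exp(Ct^{1-\sigma})$, which no expansion of finite order can offset. We show that the loss is at most a fixed power of $t$.

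To see the mechanism, suppose that the background is an exact small traveling wave of period $2\pi$ and speed $c\approx-1$. Then $V$ has period $\pi$, so translation by $\pi$ commutes with the linearized flow. The flow also preserves the symplectic form $\la\p_x^{-1}\cdot,\cdot\ra$. Hence it conserves
\[
\int\Big(w_x^2+(V+c)w^2+\frac{w(x)}\pi\int_{x-\pi}^{x+\pi}w\Big)dx,
\]
with no need for derivatives of $V$. At zero amplitude this form has the symbol
\begin{equation}\label{b}
b(\xi)=\xi^2-1+\frac{2\sin\pi\xi}{\pi\xi},
\end{equation}
which is positive except for double zeros at $\xi=\pm1$. Of the two null modes, the amplitude mode becomes positive for the defocusing sign, and the translation mode stays null. We adapt this form to $u_N$ by using $\theta$ as the space variable. We then correct it so that it annihilates the translation mode of $u_N$.

Several ingredients have precedents. The use of an energy that controls the amplitude component, supplemented by an $L^2$ term of weight about $t^{\sigma-2}$, is due to Kawamoto--Mizutani \cite{KM1,KM2} for the Schr\"odinger equation. Linearization around a high-order WKB solution with a related energy appears in Chiron--Rousset \cite{CR}. Deconinck--Nivala \cite{DN} made the Hamiltonian of periodic waves semidefinite for $p=3$ by adding a higher conservation law; the nonlocal form above needs no integrability. For small periodic waves with smooth $f$, see also \cite{ARS}. The expansion is of Whitham type \cite{Wh} (compare \cite{GV,SW}), and the final compactness argument is the one used for multi-solitons, as in \cite{Ma}.

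\subsection{Organization of the paper}
Section \ref{secex} proves the energy estimate and Theorem \ref{thm2} (1). Section \ref{secun} proves Theorem \ref{thm2} (2). Appendix \ref{app} contains the proofs of Proposition \ref{propapp} and of a localization lemma.

\section{Proof of Theorem \ref{thm2}: Global existence}\label{secex}

For $0<\delta<1$ let $f_\delta(u)=((\delta^2+u^2)^\sigma-\delta^{2\sigma})u$. This function is smooth, $f_\delta'\ge0$, and $f_\delta'\to f'$ locally uniformly as $\delta\to0$. Consider
\begin{equation}\label{reg}
\p_tu+\p_x^3u=\p_xf_\delta(u),\qquad u(T)=u_N(T)\in H^3.
\end{equation}
By Kato \cite{Ka}, \eqref{reg} has a global solution $u^{\delta,T}\in C(\R,H^3)\cap C^1(\R,L^2)$ that conserves mass and energy. The potential energy is nonnegative, so $u^{\delta,T}$ is bounded in $L^\infty(\R,H^1)$ uniformly in $\delta$ and $T$.

\begin{proposition}\label{propmain}
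For large $N$ there are $T_0$ and $C$ with the following property. If $T>T_0$ and $\delta$ is small enough depending on $T$, then
\[
\|u^{\delta,T}(t)-u_N(t)\|_{H^1}\le Ct^{-N/2},\qquad T_0\le t\le T.
\]
\end{proposition}

In Sections \ref{secdef} and \ref{secen}, $t$ is large depending on $N$, and $o(1)$ refers to $t\to\infty$. The constants in $O^+$, and in bounds with a factor $t^\ep$, may depend on $N$. Each such bound is used with a power of $t$ to spare, so all other constants there are independent of $N$.

\subsection{The linearized equation and the modified energy}\label{secdef}
Since $k=K+O^+(\varrho)$, we can use $s=\theta(t,x)$ as the space variable. Sobolev norms in $x$ and $s$ are equivalent uniformly in $t$. A prime or $\p$ denotes the $s$-derivative at fixed $t$, and a dot denotes the $t$-derivative at fixed $s$. For $F(t,y,s)$ with $y=y(t,s)$ we have $F'=F_s+\p^{\rm sl}F$, where $\p^{\rm sl}=(tk)^{-1}\p_y$. Because $s/t=\Theta+\phi$, the classes $O^+$ do not change if $s/t$ replaces $y$ as the slow variable.

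Put $\kappa=k^3$ and $q=w/k$. The equation $w_t+w_{xxx}=(Vw)_x$ becomes $\dot q=\p\cL q$, where
\[
\cL=\cL_0+P,\qquad \cL_0=-\p\kappa\p-\kappa,\qquad P=kV+k^3-\omega-k(kk')'.
\]
The translation mode $\psi=u_N'$ satisfies
\begin{equation}\label{psi}
\cL\psi=\dot u_N-e.
\end{equation}
We have $V=pg|\sin s|^{p-1}(U/\sin s)^{p-1}$, so Proposition \ref{propapp} (1) gives
\begin{equation}\label{P}
P=h+Kg\,v(s)+O^+(\varrho^2),\qquad v(s)=p|\sin s|^{p-1}-c_p.
\end{equation}
The functions $v\cos^2s$ and $v\sin s\cos s$ have mean zero, and $v\sin^2s$ has mean $\sigma c_p$. We also use the derivative along rays,
\begin{equation}\label{D}
\cD F=\dot F-2\kappa\p^{\rm sl}F=F_t-t^{-1}(y+2k^2+\omega/k)F_y.
\end{equation}
The factor $y+2k^2+\omega/k$ is $O^+(\varrho)$ on $I$ and equals $y+3K^2-h/K$ outside $I$.

\smallskip\noindent\emph{Norms.}
Let $\Lambda=-\p^2-1$, $d(q)=\|\Lambda q\|_{H^{-1}}$, $\tau q=q(\cdot+\pi)$, and
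\[
\cB q(s)=\frac1\pi\int_{s-\pi}^{s+\pi}q,\qquad \cS=\p\cB=\frac{\tau-\tau^{-1}}\pi.
\]
Fix an even $\jmath\in C_c^\infty(\R)$ with integral one whose Fourier transform has double zeros at $\pm2$. Define the phase component, the amplitude component and the remainder of $q$ by
\[
\Pc q=2\jmath*(q\cos s),\qquad \Ps q=2\jmath*(q\sin s),\qquad q=\Pc q\cos s+\Ps q\sin s+q^\perp.
\]
The Fourier multipliers involved vanish at $\xi=\pm1$, so
\begin{equation}\label{good}
\|q^\perp\|_{H^1}+\|(\Pc q)'\|+\|(\Ps q)'\|+\|q+\tau q\|+\|\cB q\|_{H^1}\lesssim d(q).
\end{equation}
With $\mu=(g+h+m)^{1/2}$, set
\begin{align*}
\|q\|_Y^2&=d(q)^2+\|\mu q\|^2,\\
\|q\|_X^2&=d(q)^2+\|g^{1/2}\Ps q\|^2+\|(h+m)^{1/2}q\|^2.
\end{align*}
An operator has \emph{bounded range} if it enlarges supports by at most a fixed amount. The weights $\varrho$, $\mu$ and $(g+m)^{1/2}$ have logarithmic $s$-derivatives $O(t^{-1+\ep})$, and so does $\alpha$ on $\{a\ge t^{-2N}\}$. In estimates they can therefore be moved through translations and compactly supported convolutions. We have
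\begin{equation}\label{weights}
t^\ep\varrho=o(\mu),\qquad m^{1/2}\|q\|_{H^1}\lesssim\|q\|_X\lesssim\|q\|_Y\lesssim\|q\|_{H^1}.
\end{equation}
In particular $|P|\lesssim\mu^2$. Since $\cL q=\kappa\Lambda q-\kappa'q'+Pq$, it follows that
\begin{equation}\label{Lq}
\|\cL q\|_{H^{-1}}\lesssim\|q\|_Y.
\end{equation}

\noindent\emph{The energy.}
Let $\cK=\frac12(\kappa\cB+\cB\kappa)$ and $\cE_0=\cL_0+\cK$. With $b$ as in \eqref{b} and $D=-i\p$,
\begin{equation}\label{E0}
\cE_0=\tfrac12\big(\kappa b(D)+b(D)\kappa\big)+\tfrac12\kappa''.
\end{equation}
We call $\{g\ge m/2\}$ the \emph{core}. The cutoff $\chi_*=\chi(8g/m)=O^+(1)$ equals one at any bounded distance from the core. For large $N$ it is supported in $\{a\ge2t^{-2N}\}$.

\begin{lemma}\label{lemzeta}
On $\operatorname{supp}\chi_*$, the function $\zeta=\dot u_N+\cK\psi$ is $O^+(\alpha\varrho/t)$ in $C^2$.
\end{lemma}

\begin{proof}
We have $2\cK\psi=\kappa\cS u_N+\cS(\kappa u_N)-\cB(\kappa'u_N)$. Suppose that $F=O^+(\alpha)$ is $\pi$-antiperiodic in $s$. Taylor's formula in the slow variable gives $\cS F=-2\p^{\rm sl}F+O^+(\alpha t^{-2})$ and $\cB F=O^+(\alpha/t)$. Hence
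\[
\zeta=\cD u_N-\kappa'u_N+O^+(\alpha t^{-2}).
\]
By \eqref{D}, $\cD u_N=-u_N/(2t)+O^+(\alpha\varrho/t)$. Also $\kappa'=3kk_y/t=-1/(2t)+O^+(\varrho/t)$. The leading terms cancel.
\end{proof}

On $\operatorname{supp}\chi_*$ we have $\psi=\alpha(U_s+O^+(1/t))$ in $C^2$, and so $\Pc\psi=\alpha(1+O^+(\varrho))$. Therefore $\zeta_1=\chi_*\zeta/\Pc\psi$ and $\zeta_2=\zeta_1\psi/\Pc\psi$ are $O^+(\varrho/t)$ in $C^2$. Define the symmetric operator
\[
\cC=-\zeta_1\Pc-\Pc^*\zeta_1+\Pc^*\zeta_2\Pc.
\]
It satisfies $\cC\psi=-\chi_*\zeta$ and, by \eqref{weights},
\begin{equation}\label{C}
t\|\cC q\|_{H^2}=o(1)\|q\|_Y,\qquad |\la\cC q,q\ra|+t|\la\dot\cC q,q\ra|=o(1)\|q\|_Y^2.
\end{equation}
Finally, put
\[
\cM=\cK+\cC,\qquad \cE=\cL+\cM,\qquad \cR=\dot\cE+\cM\p\cL-\cL\p\cM.
\]
Since $\cM$ maps $H^1$ to $H^2$, both $\cE$ and $\cR$ are symmetric operators from $H^1$ to $H^{-1}$. They have bounded range. Near the core, $\cM\psi=-\dot u_N$. Together with \eqref{psi}, this gives $\cE\psi=-e$ there, and
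\[
(\cM\p\cL-\cL\p\cM)\psi=\cM(\dot\psi-e')+\cL\dot\psi.
\]
Thus $\cR\psi=-\dot e-\cM e'$. After an integration by parts, $\cM e'$ is bounded by local suprema of $e$. Hence
\begin{equation}\label{null}
|\cE\psi|+|\cR\psi|\le t^{-N}\alpha\qquad\text{at any bounded distance from the core.}
\end{equation}
The modified energy, and its derivative along $\dot q=\p\cL q$, are
\[
Q[q]=\la(\cE+m)q,q\ra,\qquad R[q]=\la\cR q,q\ra+\dot m\|q\|^2-2m\la\cL q,q'\ra.
\]

\subsection{Energy estimate}\label{secen}

\begin{proposition}\label{propen}
There is $C_0$, independent of $N$, such that for large $t$ and all $q\in H^2$,
\[
t^{-2}\|q\|_{H^1}^2\le Q[q]\lesssim\|q\|_{H^1}^2,\qquad |R[q]|\le C_0t^{-1}Q[q].
\]
\end{proposition}

We first prove estimates in the norm $Y$, which is too strong on the phase component. We then improve them by means of \eqref{null}. Let $\cE_\flat=\cE_0+h+\sigma c_p\Ps^*Kg\Ps$.

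\begin{lemma}\label{lemY}
For large $t$ the following hold.
\begin{enumerate}
\item $\la\cE_\flat q,q\ra+m\|q\|^2\sim\|q\|_X^2$.
\item $\la(\cE-\cE_\flat)q,q\ra=o(1)\|q\|_Y^2$.
\item $|\la\cR q,q\ra|\lesssim t^{-1}\|q\|_Y^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Weyl calculus in the variable $s/t$, with semiclassical parameter $1/t$ \cite[Theorems 4.18 and 4.23]{Zw}. In a symmetric product or a commutator, the remainder is smaller than the leading term by a factor $t^{-2}$. Suppose that $c(s/t)$ has bounded derivatives and that $r=(\xi^2-1)^2\tilde r(\xi)$, where all derivatives of $\tilde r$ are $O(\la\xi\ra^{-2})$. Then $\mathrm{Op}(cr)=\Lambda\,\mathrm{Op}(c\tilde r)\Lambda+O(t^{-2})$ from $H^1$ to $H^{-1}$. Therefore
\begin{equation}\label{weyl}
|\la\mathrm{Op}(cr)q,q\ra|\lesssim d(q)^2+t^{-2}\|q\|_{H^1}^2\lesssim\|q\|_Y^2.
\end{equation}

(1) Euler's product gives $b=(\xi^2-1)(1-2b_1)$ with $b_1=\prod_{n\ge2}(1-\xi^2/n^2)$. We have $b_1(1)=1/2$ and $b_1'<0$ on $(0,2)$. Also $b\ge\xi^2-1-1/\pi$ for $|\xi|\ge2$. Hence $b=b_2^2$ for a smooth symbol $b_2$ with $|b_2|\sim|\xi^2-1|\la\xi\ra^{-1}$. By \eqref{E0},
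\[
\la\cE_0q,q\ra=\|\kappa^{1/2}b_2(D)q\|^2+O(t^{-2})\|q\|_{H^1}^2.
\]
Since $t^{-2}=o(m)$ and $\sigma c_p>0$, this proves (1).

(2) In view of \eqref{P}, \eqref{weights} and \eqref{C}, we need only consider $\int Kgvq^2$. Insert the decomposition of $q$. By \eqref{good}, the terms containing $q^\perp$ are $O(t^{-\sigma/2})\|q\|_Y^2$. The functions $v\cos^2s$, $v\sin s\cos s$ and $v\sin^2s-\sigma c_p$ have bounded primitives, and we integrate by parts in the corresponding terms. If the derivative falls on $\Pc q$ or $\Ps q$, we get $O(t^{-\sigma/2})\|q\|_Y^2$. If it falls on $Kg$, we get a factor $O^+(\varrho/t)=o(\mu^2)$. What remains is $\sigma c_p\int Kg(\Ps q)^2$.

(3) Let $\cJ=\kappa\cS+\cS\kappa$. This operator is antisymmetric, and $2\p\cK=\cJ+\kappa'\cB$. Therefore
\begin{align*}
\la\cR q,q\ra={}&\la(\dot\cE_0+\tfrac12[\cJ,\cL_0])q,q\ra+\la(\dot P+\cJ P)q,q\ra\\
&-\la\kappa'\cB q+2(\cC q)',\cL q\ra+\la\dot\cC q,q\ra.
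\end{align*}
The second line is $O(t^{-1})\|q\|_Y^2$ by \eqref{good}, \eqref{Lq} and \eqref{C}.

Put $S(\xi)=\frac2\pi\sin\pi\xi$. Up to an error $O(t^{-3})$ from $H^1$ to $H^{-1}$, the operator $\dot\cE_0+\frac12[\cJ,\cL_0]$ has the Weyl symbol
\[
\dot\kappa\,b(\xi)+\kappa\kappa'\big((\xi^2-1)S_\xi-2\xi S\big).
\]
Both functions of $\xi$ have double zeros at $\pm1$. The coefficients $t\dot\kappa$ and $t\kappa\kappa'$ have bounded derivatives in $s/t$. So \eqref{weyl} bounds this term by $Ct^{-1}\|q\|_Y^2$.

Finally, let $P_\tau=\pi^{-1}(\kappa+\tau\kappa)(\tau P-P)$. A change of variable gives $\la\cJ Pq,q\ra=\int P_\tau\,q\,\tau q$, and so
\[
\la(\dot P+\cJ P)q,q\ra=\int(\dot P-P_\tau)q^2+\int P_\tau\,q\,(q+\tau q).
\]
The function $P$ is $\pi$-periodic in $s$. Its first two $y$-derivatives are $O(\mu)$, by \eqref{h}, \eqref{P} and \eqref{weights}. Hence $P_\tau=O(\mu/t)$ and $\dot P-P_\tau=\cD P+O(\mu t^{-2})$. Moreover, \eqref{h} and \eqref{D} give
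\[
\cD h=O(h/t),\qquad \cD(Kg)=-\sigma Kg/t+O^+(\varrho^2/t).
\]
Thus $\dot P-P_\tau=O(\mu^2/t)$, and \eqref{good} completes the proof.
\end{proof}

The next lemma is proved in Appendix \ref{app2}. Let $\psi_0=\alpha\cos s$.

\begin{lemma}\label{lemloc}
Let $B:H^1\to H^{-1}$ be symmetric and of bounded range. Suppose that $|\la Bq,q\ra|\le\lambda\|q\|_Y^2$ for all $q$, and that $|B\psi_0|\le\lambda m\alpha$ in the core. Then $|\la Bq,q\ra|\lesssim\lambda\|q\|_X^2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{propen}]
Set
\[
\psi_1=\chi_*\frac{\psi-\psi_0}{\Pc\psi_0},\qquad \cT=1+\psi_1\Pc.
\]
Then $\psi_1=O^+(\varrho)$ in $C^2$, so $\cT=1+o(1)$ on $L^2$, $H^1$ and $Y$. Also $\cT\psi_0=\psi$ near the core. We write $q=\cT\hat q$.

Both $b$ and the Fourier transform of $\jmath$ have double zeros at the relevant frequencies. Hence $\cE_0\psi_0$, $\Ps\psi_0$ and $\cE_\flat\psi_0$ are $O^+(\alpha t^{-2})=o(m\alpha)$ in the core. By \eqref{null} and Lemma \ref{lemY}, Lemma \ref{lemloc} applies to $\cT^*\cE\cT-\cE_\flat$ with $\lambda=o(1)$. It also applies to $t\cT^*\cR\cT$ with $\lambda\lesssim1$. We obtain
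\begin{equation}\label{QX}
Q[q]\sim\|\hat q\|_X^2,\qquad |\la\cR q,q\ra|\lesssim t^{-1}\|\hat q\|_X^2.
\end{equation}
With \eqref{weights}, this gives the bounds for $Q$.

It remains to estimate $m\la\cL q,q'\ra$. With $P_1=P-h$,
\[
-2\la\cL q,q'\ra=\int\big(\kappa'(q')^2-\kappa'q^2+h'q^2\big)-2\int P_1qq'.
\]
The first integral is $O(t^{-1})\|q\|_{H^1}^2$. Since $mt^{-\sigma/2}=t^{-1}m^{1/2}$, it suffices by \eqref{weights} and \eqref{QX} to show that
\begin{equation}\label{mass}
\Big|\int P_1qq'\Big|\lesssim t^{-\sigma/2}\|\hat q\|_X\|q\|_{H^1}+t^{-1}\|q\|^2.
\end{equation}
Write $q=\varphi\psi_2+r$, where
\[
\varphi=\Pc\hat q,\qquad \psi_2=\cos s+\psi_1,\qquad r=\Ps\hat q\sin s+\hat q^\perp.
\]
We have $|P_1|\lesssim g+m\lesssim t^{-\sigma/2}(g+m)^{1/2}$. So \eqref{good} gives
\[
\|P_1r\|+\|P_1r'\|+\|P_1\varphi'\|\lesssim t^{-\sigma/2}\|\hat q\|_X.
\]
This leaves only $\int\varphi^2P_1\psi_2\psi_2'$. Let
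\[
F=\tfrac12\chi_*\kappa\,(U_s^2+U_{ss}^2-1)=O^+(\varrho).
\]
Multiplying \eqref{frozen} by $U_{ss}$ shows that $F'=\chi_*P_1U_sU_{ss}+O^+(\varrho/t)$. Where $\chi_*=1$, we have $\psi_2=U_s+O^+(1/t)$ in $C^1$. Elsewhere $|P_1|\lesssim m\le1/t$. Therefore $P_1\psi_2\psi_2'=F'+O(1/t)$ everywhere. Since
\[
\Big|\int\varphi^2F'\Big|=2\Big|\int F\varphi\varphi'\Big|\lesssim t^{-\sigma/2}\|q\|\,\|\hat q\|_X,
\]
we obtain \eqref{mass}.
\end{proof}

\subsection{Nonlinear estimates and proof of Proposition \ref{propmain}}
From now on, constants other than $C_0$ may depend on $N$, but not on $T$ or $\delta$. Choose $\delta$ so small that $|f_\delta'-f'|\le T^{-2N}$ on a fixed interval containing the values of $u^{\delta,T}$ and $u_N$. Let $w=u^{\delta,T}-u_N$ and $q=w/k$.

The error $e$ need not belong to $H^1$, so we split it as
\[
-e/k=e_1'+e_2,\qquad e_2=-(1-\p^2)^{-1}(e/k),\qquad e_1=-e_2'.
\]
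Then $\|e_1\|+\|\dot e_1\|+\|e_2\|_{H^1}\lesssim t^{-N}$, and
\[
\dot q=\p(\cL q+\cN)+e_2,\qquad \cN(t,s,q)=f_\delta(u_N+kq)-f(u_N)-Vkq+e_1.
\]
Let $G(t,s,q)=\int_0^q\cN(t,s,r)\,dr$, let $\dot G$ be its derivative at fixed $(s,q)$, and put $H=Q[q]+2\int G\,ds$. The function $Z=\cL q+\cN$ belongs to $H^1$, because $Z'=\dot q-e_2\in L^2$. Thus $\la Z,Z'\ra=0$, and
\begin{equation}\label{H}
\frac{dH}{dt}=R[q]+2\int\dot G-2\la((\cM+m)q)',\cN\ra+2\la Z+(\cM+m)q,e_2\ra.
\end{equation}

For bounded $u$ and $w$, we have $|f(u+w)-f(u)-f'(u)w|\lesssim|w|^{1+\sigma}$. For $u\ne0$ we also have
\begin{equation}\label{taylor}
|u|^{1-\sigma}\big|f(u+w)-f(u)-f'(u)w-\tfrac12f''(u)w^2\big|\lesssim|w|^{2+\sigma}.
\end{equation}
If $|w|\le|u|/2$, Taylor's formula bounds the left side by $C|u|^{\sigma-1}|w|^3$. Otherwise one estimates each term separately.

The zeros of $U$ lie at the fixed points $s\in\pi\mathbb Z$, so $|\dot U|\lesssim|U|$. By \eqref{tame}, $|\dot\alpha|\lesssim\alpha^{1-\sigma}$. Hence $|\dot u_N|\lesssim|u_N|^{1-\sigma}$. Up to a factor $1/k$, the part of $\dot G$ in which the derivative falls on $u_N$ (with $f$ in place of $f_\delta$) is $\dot u_N$ times the remainder in \eqref{taylor}. It vanishes where $u_N=0$. Consequently
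\[
|G|+|\dot G|\lesssim|q|^{2+\sigma}+(|e_1|+|\dot e_1|)|q|+T^{-2N}(|u_N|+|\dot u_N|+|q|)|q|.
\]

Suppose that $\|q\|_{H^1}\le t^{-N/2}$ on $[t_*,T]$, where $t_*\ge T_0$. Put $\ell=N(1+\sigma/2)$. On this interval,
\[
\|\cN\|\lesssim t^{-N(1+\sigma)/2},\qquad \int(|G|+|\dot G|)\lesssim t^{-\ell}.
\]
Since $\cM$ is bounded on $H^1$, \eqref{H} and Proposition \ref{propen} give
\[
\Big|\frac{dH}{dt}\Big|\le\frac{C_0}t|H|+Ct^{-\ell},\qquad H(T)=0.
\]
Choose $N$ so that $\ell>C_0+1$ and $N\sigma>6$. Gronwall's inequality gives $|H|\lesssim t^{1-\ell}$, and then
\[
\|q\|_{H^1}^2\le t^2Q[q]\lesssim t^{3-\ell}=o(t^{-N}).
\]
For large $T_0$ this improves the assumed bound. Since $q(T)=0$, the proposition follows by continuity. \qed

\subsection{Proof of Theorem \ref{thm2} (1)}
Take $T_n\to\infty$ and $\delta_n\to0$ as in Proposition \ref{propmain}, and put $u^n=u^{\delta_n,T_n}$. This sequence is bounded in $L^\infty(\R,H^1)$, and its time derivatives are bounded in $L^\infty(\R,H^{-2})$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly on $\R^2$, and weakly in $H^1$ for each $t$. The limit $u$ is weakly continuous in $H^1$ and solves \eqref{gKdV}. Lower semicontinuity gives $\|u-u_N\|_{H^1}\le Ct^{-N/2}$ for $t\ge T_0$. Since $\p_xf(u)\in L^\infty(\R,L^2)$, Duhamel's formula shows that $u\in C(\R,L^2)$. \qed

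\section{Proof of Theorem \ref{thm2}: Uniqueness}\label{secun}

Let $2<p<3$. We first check that the solution constructed above satisfies \eqref{class}. On a time interval $J$ of length at most one, the estimates of Kenig--Ponce--Vega \cite{KPV} bound
\[
\|v_{xx}\|_{L^\infty_xL^2_J}+\|v\|_{L^2_xL^\infty_J}+\|v_x\|_{L^4_JL^\infty_x}+\||D_x|^{1/4}v_x\|_{L^4_JL^\infty_x}
\]
by $C\|v_0\|_{H^1}$, for $v=e^{-t\p_x^3}v_0$. Let $M_J=\|\p_xf_{\delta_n}(u^n)\|_{L^2_JH^1}$. By Duhamel's formula, the same four norms of $u^n$ are $O(1+|J|^{1/2}M_J)$.

On bounded sets, $|f_\delta''|\lesssim1$ and $|f_\delta'(u)|\lesssim|u|$ uniformly in $\delta$. H\"older's inequality therefore gives $M_J\lesssim(1+|J|^{1/2}M_J)^2$. By continuity, $M_J\lesssim1$ on all intervals of a fixed small length. Passing to the limit, $u$ is bounded in $L^4((t,t+1),C^{5/4})$ uniformly in $t$. Now \eqref{class} follows from $\|w_x\|_{L^\infty}\lesssim\|w\|_{L^\infty}^{1/5}\|w\|_{C^{5/4}}^{4/5}$.

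Let $u^{(1)}$ and $u^{(2)}$ be two solutions in the stated class, and put $\nu=N/10$. Their difference $w$ solves
\[
w_t+w_{xxx}=((V+V_1)w)_x,\qquad V_1=\int_0^1f'(u^{(2)}+rw)\,dr-V.
\]
We have $\|V_1\|_{L^\infty}\lesssim t^{-\nu}$. Since $f''$ is H\"older continuous of order $p-2$, the norm $\|\p_xV_1\|_{L^\infty}$ is integrable near $t=\infty$ for large $N$. Let $\mathfrak n=\sup_{t\ge T}t^\nu\|w(t)\|<\infty$, where $T$ is large. We show that $\mathfrak n=0$.

\smallskip\noindent\emph{Step 1: a negative norm.}
The function
\[
z(t)=-\int_t^\infty e^{-(t-t')\p_x^3}\big((V+V_1)w\big)(t')\,dt'
\]
satisfies $z_x=w$ and $\|z\|\lesssim t^{1-\nu}$. In the variables $(t,s)$ it solves $\dot z=\cL z'+V_1w$.

By Proposition \ref{propen}, $\cE+m$ is invertible from $H^1$ to $H^{-1}$. Let $r=(\cE+m)^{-1}z$ and $Q_*=\la r,z\ra=Q[r]$. Then $\cL r\in H^1$, $r\in H^2$, and
\[
\|z\|_{H^{-1}}^2\lesssim Q_*\le t^2\|z\|^2,\qquad \|r\|\le tQ_*^{1/2}.
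\]
Since $\la\cL r,(\cL r)'\ra=0$, we have $dQ_*/dt=-R[r]+2\la r,V_1w\ra$. Thus
\[
\Big|\frac d{dt}Q_*^{1/2}\Big|\le\frac{C_0}{2t}Q_*^{1/2}+Ct^{1-2\nu}\mathfrak n.
\]
If $\nu>C_0+3$, we can integrate from infinity. Returning to the variable $x$, we get
\begin{equation}\label{neg}
\|w(t)\|_{H^{-2}}\lesssim t^{2-2\nu}\mathfrak n,\qquad t\ge T.
\end{equation}

\noindent\emph{Step 2: local smoothing.}
Let $\Gamma=\Gamma(x/t)$ be smooth, nonincreasing, valued in $[1,2]$ and constant near $\pm\infty$, with $\Gamma_y<0$ near $I$. Let $\chi_I(x/t)$ be a cutoff that equals one on $I$ and is supported where $\Gamma_y<0$. Kato's identity, which extends to $w\in L^\infty_tH^1$ by mollification, reads
\[
\frac d{dt}\int\Gamma w^2=\int\big(\Gamma_t+\Gamma_{xxx}-\Gamma_x(V+V_1)+\Gamma(V+V_1)_x\big)w^2-3\int\Gamma_xw_x^2.
\]
The function $V_x$ is bounded and supported in $\{y\in I\}$. So the right side is at least
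\[
\frac ct\|(\chi_Iw)_x\|^2-C\|\chi_Iw\|^2-\Big(\frac{C_1}t+C\|\p_xV_1\|_{L^\infty}\Big)\int\Gamma w^2,
\]
where $c>0$ and $C_1$ does not depend on $N$. Since $C\le ct^{-1}\xi^2+C't^2\la\xi\ra^{-4}$, the first two terms together are at least $-C''t^2\|w\|_{H^{-2}}^2$.

Take $2\nu>C_1+7$. Integrating from infinity and using \eqref{neg}, we find $\|w(t)\|^2\lesssim t^{7-4\nu}\mathfrak n^2$. Hence $\mathfrak n^2\le CT^{7-2\nu}\mathfrak n^2$ with $C$ independent of $T$, and $\mathfrak n=0$ for large $T$.

For $t\le T$ we have $\frac d{dt}\|w\|^2=\int\widetilde V_xw^2$, where $\widetilde V=\int_0^1f'(u^{(2)}+rw)\,dr$. Since $\widetilde V_x\in L^1_{\rm loc}(\R,L^\infty)$, it follows that $w\equiv0$. Finally, by Proposition \ref{propapp} (3), the solution for $N'\ge N$ also satisfies \eqref{class} for $N$. The solution is therefore independent of $N$. \qed

\appendix
\section{Proofs of two technical results}\label{app}

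\subsection{Proof of Proposition \ref{propapp}}\label{app1}
A bar denotes the mean over $s\in[0,2\pi]$.

\smallskip\noindent\emph{Step 1: the profile equation.}
On $I$ we have $k=k_0+\phi_y$ and
\begin{equation}\label{eik}
\omega-k^3=(t\p_t+1)\phi-3k_0\phi_y^2-\phi_y^3.
\end{equation}
On $\Omega=\{a>0\}$, put $\mathrm d=\p_y+a_y/a$. Substitution gives $e=\alpha\cF$ with $\cF=\cF^0+t^{-1}\cF^1$, where
\begin{align*}
\cF^0&=(\omega-k^3)U_s+k^3(U_s+U_{sss})-gk\,\p_sf(U),\\
\cF^1&=(t\p_t-\tfrac12-y\,\mathrm d)U+3(k^2\mathrm d+kk_y)U_{ss}-g(\mathrm d+2\sigma a_y/a)f(U)+t^{-1}\cF^2.
\end{align*}
Here $\cF^2$ is linear in $U$, $U_s$ and their $y$-derivatives. Its coefficients are polynomials in $t^{-1}$, $k$, $a_y/a$ and their $y$-derivatives.

We note two cancellations. First, $\overline{\cF^0U}=0$ for every $U$. Second, if $U=\sin s$ and $\phi=0$, the first two terms of $\cF^1$ cancel, because $y=-3k_0^2$ and $3k_0\p_yk_0=-1/2$.

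Let $E^r$ be the space of $\pi$-antiperiodic $C^r$ functions that vanish at $s=0$. The map $U\mapsto U/\sin s$ is bounded from $E^1$ to $C^0$. Hence
\[
U\mapsto|U|^{p-1}=|\sin s|^{p-1}(U/\sin s)^{p-1}
\]
is analytic from a neighborhood of $\sin s$ in $E^1$ to $C^0$. The terms $f(U)$, $\p_sf(U)$ and $\p_yf(U)$ are products of $|U|^{p-1}$ with $U$, $pU_s$ and $pU_y$. So $\cF$ can be expanded by Taylor's formula.

\smallskip\noindent\emph{Step 2: a formal solution.}
Let $\mathscr A$ consist of the smooth functions on $\Omega$ whose derivatives of every order are $O(a^{-\ep})$ for all $\ep>0$. Their values may lie in $\R$, $E^3$ or $C^0$. By \eqref{tame}, $a_y/a\in\mathscr A$. We consider formal sums of monomials $g^it^{-j}$, of degree $i+j$, with coefficients in $\mathscr A[\log t]$. The operators $t\p_t$ and $\p_y$ act through $t\p_tg=-\sigma g$ and $\p_yg=2\sigma(a_y/a)g$. They preserve the degree.

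We seek $\phi=\sum_{n\ge1}\phi_n$ and $U=\sin s+\sum_{n\ge1}U_n$, with $\phi_n$ and $U_n$ of degree $n$, such that $\cF=0$ and $\mathcal H:=\overline{\cF^1U}=0$. Suppose that the terms of degree less than $n$ have been chosen so that $\cF$ and $\mathcal H$ start at degree $n$. For $n=1$ this holds by the second cancellation. By the first, $\overline{\cF U}=t^{-1}\mathcal H$. So the part $\cF_n$ of degree $n$ satisfies $\overline{\cF_n\sin s}=0$.

Write $U_n=\rho_n\sin s+Z_n$, with $Z_n$ valued in $E^3$ and $\overline{Z_n\sin s}=0$. Adding $\phi_n$ and $U_n$ changes $\cF_n$ by
\[
(t\p_t+1)\phi_n\cos s+k_0^3(\p_s+\p_s^3)Z_n.
\]
The operator $\p_s+\p_s^3$ maps such functions $Z_n$ isomorphically onto the continuous antiperiodic functions orthogonal to $\sin s$ and $\cos s$. On the coefficient of $g^it^{-j}$, the operator $t\p_t+1$ acts as $\p_{\log t}+1-i\sigma-j$. This is bijective on polynomials if $i\sigma+j\ne1$, and surjective in any case. So we can choose $\phi_n$ and $Z_n$ to cancel $\cF_n$. If $i\sigma+j=1$, we take the constant term of the polynomial to be $\vartheta$ for $(i,j)=(0,1)$, and zero otherwise.

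The part of $\mathcal H$ of degree $n$ changes by $\frac12t\p_t\rho_n$, plus terms determined by $\phi_n$ and $Z_n$. Since $t\p_t$ is bijective in positive degree, one choice of $\rho_n$ cancels it. This completes the induction.

At the first step $\cF_1=-gk_0\p_sf(\sin s)$, and so
\[
\phi_1=\frac{c_pk_0g}{1-\sigma}+\frac\vartheta t.
\]
The recursion for the monomials with $j=0$ is closed and does not involve $\vartheta$. Among these monomials no logarithm occurs for $i\sigma<1$, and a single one can occur for $i\sigma=1$. Thus the terms of $t\phi$ with $i\sigma+j\le1$ add up to $\vartheta+\sum\gamma_i\Phi_i$. This defines the functions $\Phi_i$ in \eqref{profile}. They belong to $a^{2i\sigma}\mathscr A$, and so they extend by zero to $C_c^\infty(\R)$. Up to logarithms, every other term of $t\phi$ decays at least like $t^{-\beta}$, because $\beta\le\sigma$.

\smallskip\noindent\emph{Step 3: truncation.}
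Let $n$ be the least integer with $n\sigma\ge N+1$, and let $\chi_N=\chi(t^{2N}a)$. Define, for all $y$,
\[
\phi=\phi_1+\chi_N(\phi_2+\dots+\phi_n),\qquad U=\sin s+\chi_N(U_1+\dots+U_n).
\]
On $\{a\ge t^{-2N}\}$, the cutoff $\chi_N$ and all elements of $\mathscr A[\log t]$ are $O^+(1)$. With \eqref{eik}, this gives (1).

Where $\chi_N=1$, Taylor's formula gives $\cF=O^+(\varrho^{n+1})=O^+(t^{-N-1})$ and $\cF^1=O^+(\varrho)$. Hence $\cF^0=O^+(\varrho/t)$, which is \eqref{frozen}. Where $a\le2t^{-2N}$, each term of $e$ and $\dot e$ contains $a$ or one of its derivatives. It is therefore $O(t^{-1/2}a^{2/3})$ by \eqref{tame}. Since $e$ is supported in $|x|\lesssim t$, (2) follows.

For (3), the region $a\le2t^{-2N}$ is negligible in the same way. Outside it, $U-\sin s=O^+(t^{-\sigma})$, and $\theta$ differs from the phase in \eqref{profile} by $O^+(t^{-\beta})$. In the same region, the profiles for $N$ and $N'$ differ by $O^+(t^{-N-1})$ in $C^3$, and their phases differ by $O^+(t^{-N})$. This proves (3). \qed

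\subsection{Proof of Lemma \ref{lemloc}}\label{app2}
We use a version of the IMS localization formula at the length scale $1/\mu_0$, where $\mu_0=(g+m)^{1/2}$. We may assume that $\lambda=1$. Write $B(q,\tilde q)=\la Bq,\tilde q\ra$, so that $|B(q,\tilde q)|\le\|q\|_Y\|\tilde q\|_Y$ by polarization.

Let $\Sigma(s)=\int_0^s\mu_0$ and $I_j=\{|\Sigma-j|\le1\}$. Take $0\le\varpi\in C_c^\infty((-1,1))$ whose integer translates sum to one, and put $\varpi_j=\varpi(\Sigma-j)$. We have $|\mu_0'|=o(\mu_0^2)$. So there are constants $\mu_j$ with $\mu_0=(1+o(1))\mu_j$ on $I_{j-3}\cup\dots\cup I_{j+3}$. Moreover,
\[
|I_j|\sim\mu_j^{-1}\to\infty,\qquad |\varpi_j'|+|\varpi_j''|\lesssim\mu_j.
\]
The identity $\Lambda(\varpi_jr)=\varpi_j\Lambda r-2(\varpi_j'r)'+\varpi_j''r$ gives
\begin{equation}\label{sum}
\sum_j\|\varpi_jr\|_Y^2\lesssim\|r\|_Y^2.
\end{equation}

Let $J$ be the set of $j$ for which $g\ge m$ somewhere on $I_j$. If $j$ is within distance $3$ of $J$, then $I_j$ lies in the core. There $h=0$ and $|\alpha'|=o(m^{1/2})\alpha$. For such $j$, let $\alpha_j$ be a value of $\alpha$ on $I_j$. On $I_j$ and its neighbors in the core, $|\alpha/\alpha_j-1|=o(m^{1/2}/\mu_j)$. Since $d(F\cos s)\lesssim\|F'\|$, we also have
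\begin{equation}\label{bump}
\|\varpi_j\psi_0\|_Y^2\lesssim\mu_j\alpha_j^2.
\end{equation}

Let $\varphi=\Pc q$. For $j\in J$, let $\varphi_j$ be the mean of $\varphi$ over $I_j$, and put $c_j=\varphi_j/\alpha_j$. For $j\notin J$, put $\varphi_j=c_j=0$. We use Poincar\'e's inequality and \eqref{good} for $j\in J$, and the bound $\mu_j^2\lesssim m$ for $j\notin J$. They give
\[
\sum_j\mu_j^2\|\varphi-\varphi_j\|_{L^2(I_j)}^2+m\sum_j\mu_j^{-1}\varphi_j^2\lesssim\|q\|_X^2.
\]
Since $|I_j\cap I_{j+1}|\sim\mu_j^{-1}$, it follows that $\sum\mu_j|\varphi_{j+1}-\varphi_j|^2\lesssim\|q\|_X^2$. With $c=\sum c_j\varpi_j$, the bound on $\alpha/\alpha_j-1$ now gives
\begin{equation}\label{cj}
\sum_j\mu_j\alpha_j^2|c_{j+1}-c_j|^2+m\|\alpha c\|^2+\|(\alpha c)'\|^2+\|\mu_0(\varphi-\alpha c)\|^2\lesssim\|q\|_X^2.
\end{equation}
Put
\[
r=q-c\psi_0=(\varphi-\alpha c)\cos s+\Ps q\sin s+q^\perp.
\]
Then $d(r)\lesssim d(q)+\|(\alpha c)'\|$, and $r=q$ on $\operatorname{supp}h$. By \eqref{good} and \eqref{cj}, $\|r\|_Y\lesssim\|q\|_X$.

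Since $\sum\varpi_j=1$, we have the identity
\begin{align*}
B(q,q)={}&B(r,r)+2\sum_{i,j}(c_i-c_j)B(\varpi_i\psi_0,\varpi_jr)-\frac12\sum_{i,j}(c_i-c_j)^2B(\varpi_i\psi_0,\varpi_j\psi_0)\\
&+2B(\psi_0,cr)+\sum_jc_j^2B(\psi_0,\varpi_j\psi_0).
\end{align*}
Because $B$ has bounded range, only the pairs with $|i-j|\le2$ contribute. By \eqref{sum}, \eqref{bump} and \eqref{cj}, the first line is $O(\|q\|_X^2)$. In the second line the test functions are supported in the core. That line is therefore bounded by
\[
2m\|\alpha c\|\,\|r\|+Cm\sum_j\mu_j^{-1}\varphi_j^2\lesssim\|q\|_X^2. \qquad\qed
\]

\end{document}
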